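\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\PP}{\mathcal P}

\begin{document}

\title{Integrable geodesic flows on real and complex flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the invariant metrics with Liouville integrable geodesic flow on all manifolds of flags in $\R^n$, $n\neq4$, and in $\C^n$. The answer is the same for polynomial, real-analytic and rational first integrals: such a metric is obtained by nesting Manakov metrics and one exceptional family with four blocks. This includes the classification of the integrable diagonal left-invariant metrics on $SO(n)$ for every $n$. In particular, the diagonal Euler equation on $\so(4)$ has a fourth rational integral only in the Manakov case and in the product case. We also treat the full flag manifolds of types $D$ and $E$, for diagonal metrics with distinct coefficients.
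\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ever since Euler solved the equations of the free rigid body, a basic question about a homogeneous Riemannian manifold has been whether its geodesics can be found by quadratures. The simplest case is that of a \emph{g.o.\ space}, whose geodesics are orbits of one-parameter groups. The g.o.\ metrics on complex flag manifolds were determined by Alekseevsky and Arvanitoyeorgos \cite{AA}, and those on real flag manifolds of classical type by Grajales, Grama and Negreiros \cite{GGN}. See \cite{CCYZ} for homogeneous spaces of compact simple groups in general.

These metrics are scarce. On a manifold of flags with $r$ blocks in $\R^n$, $n\ne4$, or in $\C^n$, an invariant metric has a Hamiltonian of the form
\[
h=\frac12\sum_{1\le i<j\le r}c_{ij}\,|M_{ij}|^2 ,
\]
and it is g.o.\ only when all the $c_{ij}$ are equal. It remains to decide for which of the other metrics the geodesic flow is integrable. For full real flags, this is the integrability problem for the $n$-dimensional rigid body with a diagonal inertia operator.

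The classical examples are the \emph{Manakov metrics} $c_{ij}=(b_i-b_j)/(a_i-a_j)$, see \cite{Man,MF}. Their integrability on flag manifolds is studied in \cite{BJ,MP,DGJ,Myk}, and further examples come from chains of subalgebras \cite{Thi}. Much less is known in the opposite direction. For distinct coefficients, Adler and van Moerbeke \cite{AvM} ($n=4$) and Haine \cite{Hai} proved that only Manakov metrics on $SO(n)$ are \emph{algebraically} completely integrable. That hypothesis requires the complex flow to linearize on abelian varieties, and is far stronger than the existence of first integrals. For $n=4$, Veselov \cite{Ves} found a necessary condition for an additional analytic integral, which leaves countably many hypersurfaces undecided. Polynomial and rational integrals are investigated in \cite{MPS,PS}. To our knowledge the classification has remained open even for $n=4$.

Our main result, Theorem \ref{main}, gives this classification for all the flag manifolds above, with no genericity assumption and no bound on the degree of the integrals. The geodesic flow is Liouville integrable by polynomial, real-analytic or rational functions if and only if, for any four distinct indices $i,j,k,l$, either
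\[
\det\begin{pmatrix}1&c_{ij}+c_{kl}&c_{ij}c_{kl}\\ 1&c_{ik}+c_{jl}&c_{ik}c_{jl}\\ 1&c_{il}+c_{jk}&c_{il}c_{jk}\end{pmatrix}=0,
\]
or $c_{ij}=c_{kl}$, $c_{ik}=c_{jl}$, $c_{il}=c_{jk}$ and $c_{im}=c_{jm}=c_{km}=c_{lm}$ for every other index $m$. We also solve these equations. Their solutions are nested Manakov metrics, in which quadruples of the second kind may appear at the innermost level only. Theorem \ref{ADE} gives a similar result in types $D$ and $E$. The non-diagonal metrics that exist for $n=4$ are not covered, nor are integrals that are merely smooth.

The main new point is the necessity of the condition. We use the monodromy method of Ziglin \cite{Zig} and Morales-Ruiz and Ramis \cite{MR}. The Euler equation on $\so(4)$ contains four ordinary rigid bodies. Keeping the direction transverse to the coadjoint orbit in their variational equations forces four exponents to be integers. An identity then makes a fifth exponent purely imaginary, and this leaves only the two cases above.

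Section 2 recalls flag manifolds and their geodesic flows. Section 3 describes the metrics in the classification and constructs their first integrals. Section 4 contains the obstructions, and Section 5 the classification.

\section{Preliminaries: Flag Manifolds and Geodesic Flows}

Let $G$ be a compact connected Lie group, $H$ a closed subgroup, $(\cdot,\cdot)$ an invariant inner product on $\g$, and $\g=\mathfrak h\oplus\m$ the orthogonal decomposition. Put $N=\dim G/H$. An invariant metric is given by its metric operator $A:\m\to\m$, and we work with $C=A^{-1}$. On $T^*(G/H)=G\times_H\m$ the geodesic flow has Hamiltonian $h=\frac12(CM,M)$ and equations
\begin{equation}\label{euler}
\dot g=g\cdot CM,\qquad \dot M=[M,CM].
\end{equation}
The second one is the \emph{Euler equation}. The canonical $1$-form is $(M,g^{-1}dg)$, and its differential is denoted by $\Omega$. The momentum $\mu=\Ad(g)M$ is conserved. Functions of $\mu$ commute with $H$-invariant functions of $M$, and the bracket of two of the latter is $\pm(M,[\nabla f,\nabla f'])$. The complexified phase space $\PP=G_\C\times_{H_\C}\m_\C$ is a smooth irreducible affine variety.

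\begin{dfn}
The flow is \emph{integrable} in a class of functions if it has $N$ functionally independent, pairwise commuting first integrals in that class. We consider three classes: functions \emph{polynomial} in the momenta, \emph{real-analytic} functions on $T^*(G/H)$, and \emph{rational} functions on $\PP$.
\end{dfn}

\begin{prop}\label{classes}
Polynomial integrability implies real-analytic integrability, which implies rational integrability.
\end{prop}

\begin{proof}
The first integrals that are homogeneous polynomials of a fixed degree in the momenta (Killing tensors) form a finite-dimensional $G$-module. Hence they extend to regular functions on $\PP$. This gives the first assertion.

The second follows from Ziglin's argument \cite{Zig}. Let $f_1,\dots,f_N$ be independent commuting analytic integrals. Expand functions and forms in components homogeneous under dilation of the fibres, and write $\ord$ for the lowest degree that occurs. The lowest components $f_i^\circ$ are commuting first integrals, so they are regular on $\PP$. Suppose that $f_1^\circ,\dots,f^\circ_{k-1}$ are independent and $f_1^\circ,\dots,f_k^\circ$ are not. Their minimal algebraic relation $R$ is weighted homogeneous, and $\partial_kR(f^\circ)\ne0$. Replace $f_k$ by $R(f_1,\dots,f_k)$, whose order exceeds $\deg R$. The order of $df_1\wedge\dots\wedge df_k$ grows by exactly $\deg R-\ord f_k$, so the non-negative integer
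\[
\ord(df_1\wedge\dots\wedge df_k)-\textstyle\sum_{i\le k}\ord f_i
\]
decreases. After finitely many steps all the lowest components are independent.
\end{proof}

Let $n=l_1+\dots+l_r$. We denote by $\F$ either of the flag manifolds
\[
SO(n)/S(O(l_1)\times\dots\times O(l_r)),\qquad U(n)/(U(l_1)\times\dots\times U(l_r)),
\]
with $(X,Y)=-\tr XY$. Then $\m$ consists of the block matrices $(M_{ij})\in\g$ with $M_{ii}=0$. A metric is \emph{diagonal} if $(CM)_{ij}=c_{ij}M_{ij}$ for positive numbers $c_{ij}=c_{ji}$. In the complex case the isotropy summands are inequivalent, so all invariant metrics are diagonal. The real case is as follows.

\begin{prop}(\cite{PSM}, \cite[Section 3.1]{GGN})
If $n\ne4$, every invariant metric on the real flag manifold $\F$ is diagonal.\hfill$\qed$
\end{prop}

We also need the argument shift method.

\begin{prop}\label{shift}(\cite{Man,MF})
Let $\mathfrak u$ be a compact Lie algebra and $a\in\mathfrak u$. The functions $M\mapsto F(M+za)$, where $F$ is an invariant polynomial and $z\in\R$, commute for the Lie--Poisson bracket. So do their restrictions to the fixed subalgebra of an involution that sends $a$ to $-a$.\hfill$\qed$
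\end{prop}

We call these functions the \emph{shifts along $a$}. The second statement follows from the first by averaging over the involution. It applies to $\so(n)\subset\mathfrak u(n)$ when $a$ is diagonal.

\section{Admissible Metrics on Flag Manifolds}

\subsection{Description of the metrics}
Let $c=(c_{ij})$ be a symmetric family of real numbers indexed by the pairs of distinct elements of a finite set $I$.

\begin{dfn}
A \emph{realization} of $c$ is a family of points $P_i=(a_i,b_i)\in\R^2$, not all equal, such that
\[
b_i-b_j=c_{ij}(a_i-a_j)\qquad\text{for all }i\ne j.
\]
Its \emph{clusters} are the fibres of the map $i\mapsto P_i$.
\end{dfn}

For $u,v\in\C^3$ we define two determinants by their $i$-th rows:
\[
\Delta(u)=\det(1,u_i,u_i^2),\qquad \Psi(u,v)=\det(1,\,u_i+v_i,\,u_iv_i).
\]
With $\{i,j,k\}=\{1,2,3\}$, direct expansion gives
\begin{align}
\Psi(u,v)&=\det\bigl(1,\,v_i,\,u_ju_k-v_i(u_j+u_k)\bigr),\label{id1}\\
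1+\frac{\Psi(u,v)}{\Delta(u)}&=\sum_{i=1}^3\frac{(u_i-v_j)(u_i-v_k)}{(u_i-u_j)(u_i-u_k)}.\label{id2}
\end{align}
A \emph{quadruple} is a four-element subset of $I$. Numbering its elements from $1$ to $4$, we put
\[
u=(c_{23},c_{31},c_{12}),\qquad v=(c_{14},c_{24},c_{34}).
\]
The quadruple is \emph{Manakov} if $\Psi(u,v)=0$, that is, if the three polynomials $(x-u_i)(x-v_i)$ are linearly dependent. It is \emph{Klein} if $u=v$ and $\Delta(u)\neq0$. Neither notion depends on the numbering. Since $\Psi(u,u)=2\Delta(u)$, a quadruple with $u=v$ is of exactly one of the two kinds. A Klein quadruple can be labelled by the group $\Z_2^2=\{0,1,2,3\}$ so that $c_{pq}=u_{p+q}$.

\begin{dfn}
We define \emph{admissible} families recursively. The family $c$ is admissible if $|I|=1$, or if $I$ is a Klein quadruple, or if $c$ has a realization whose clusters carry admissible families.
\end{dfn}

Manakov metrics are those having a realization whose clusters are single indices. The next proposition is a converse of Desargues's theorem on the complete quadrangle. For the related ideal of relations among slopes, see \cite{Mar}.

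\begin{prop}\label{realize}
If $|I|\ge2$ and all quadruples are Manakov, then $c$ has a realization.
\end{prop}

\begin{proof}
The case $|I|=2$ is clear. Let $I=I'\cup\{m\}$ and take a realization of $I'$. Let $\ell_i$ be the line through $P_i$ with slope $c_{im}$. We use two facts.

(i) If $P_i,P_j,P_k$ are not collinear, then $\ell_i,\ell_j,\ell_k$ are concurrent in the projective plane. Indeed, up to homothety and translation, a triangle with side slopes $u_1,u_2,u_3$ has vertices $(u_j+u_k,u_ju_k)$. Then \eqref{id1} is the determinant of the three lines.

(ii) If $c_{ik}=c_{jk}=x$ and $c_{im}\ne c_{jm}$, then $x\in\{c_{ij},c_{km}\}$. Indeed, two of the three quadratic polynomials of $\{i,j,k,m\}$ are independent and vanish at $x$, so the third vanishes at $x$.

\emph{Case 1. The points $P_i$ lie on a line $\ell$ of slope $x$.} Join $i$ and $j$ by an edge when $c_{ij}\ne x$. This graph is disconnected on $I'$. If it is disconnected on $I$, place its components at distinct points of $\ell$. Otherwise each component of $I'$ contains some $k$ with $c_{km}\ne x$. By (ii), $c_{im}$ is then constant on each component, and different from $x$. Choose $P_m\notin\ell$, and move each $P_i$ to the point of $\ell$ seen from $P_m$ with slope $c_{im}$.

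\emph{Case 2. The points $P_i$ are not collinear.} It suffices to show that all the $\ell_i$ are concurrent. If the common point is finite, we take it as $P_m$. If not, all the $c_{im}$ are equal, and there is a realization with clusters $I'$ and $\{m\}$.

Suppose first that $P_i=P_j$ and $\ell_i\ne\ell_j$ for some $i,j$. Let $\ell$ be the line through $P_i$ with slope $c_{ij}$. By (ii), $P_i\in\ell_k$ whenever $P_k\notin\ell$. Fix one such $k$. We may assume $\ell_k\ne\ell_i$. If $P_{k'}\in\ell\setminus\{P_i\}$, then (i) applied to $i,k,k'$ gives $P_i\in\ell_{k'}$. So all the lines contain $P_i$.

Suppose now that $\ell_i$ depends only on $P_i$. Take non-collinear $P_1,P_2,P_3$, and let $P$ be the common point of their lines. Any other point $P_k$ lies on at most one side of this triangle, and at most one pair among $\ell_1,\ell_2,\ell_3$ coincides. Hence there are $i,j\le3$ with $\ell_i\ne\ell_j$ and $P_i,P_j,P_k$ not collinear. By (i), $P\in\ell_k$.
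\end{proof}

\begin{cor}\label{star}
The family $c$ is admissible if it satisfies the following condition.
\begin{itemize}
\item[$(*)$] Every quadruple is Manakov or Klein. If $Q$ is Klein and $m\notin Q$, then $c_{im}$ is the same for all $i\in Q$.
\end{itemize}
\end{cor}

\begin{proof}
In a Klein quadruple, the three coefficients at any index are distinct. So two different Klein quadruples $Q,Q'$ cannot share two indices, by $(*)$ applied to $m\in Q'\setminus Q$. If they shared exactly one index $i$, we would have $c_{im}=c_{jm}=c_{ji}$ for $j\in Q\setminus Q'$ and all $m\in Q'\setminus Q$, which is also impossible. Thus Klein quadruples are disjoint.

Delete three indices from each of them. If only one index remains, $c$ is admissible by definition. Otherwise Proposition \ref{realize} gives a realization of the remaining indices. By $(*)$ it extends to $I$, with each Klein quadruple placed at a single point. The clusters satisfy $(*)$, and we conclude by induction on $|I|$.
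\end{proof}

\begin{prop}\label{five}
Let $Q$ be a Klein quadruple and $m\notin Q$. If the other four quadruples in $Q\cup\{m\}$ are Manakov, then $c_{im}$ is the same for all $i\in Q$.
\end{prop}

\begin{proof}
Label $Q$ by $\Z_2^2$ and put $y_p=c_{pm}$. For $p+q=i\neq0$ let
\[
t_{pq}=\frac{(u_i-y_p)(u_i-y_q)}{(u_i-u_j)(u_i-u_k)}.
\]
By \eqref{id2}, the $t_{pq}$ add up to $1$ over each triangle in $Q$. Therefore $t_{0i}=t_{jk}$. Linear dependence of binary quadratic forms is invariant under M\"obius transformations. So we may first apply $x\mapsto1/(x-z)$ to all coefficients, and obtain for generic $z$
\[
\frac{(u_i-y_0)(u_i-y_i)}{(z-y_0)(z-y_i)}=\frac{(u_i-y_j)(u_i-y_k)}{(z-y_j)(z-y_k)}.
\]
Hence, for each $i$, the unordered pairs $\{y_0,y_i\}$ and $\{y_j,y_k\}$ either coincide or both contain $u_i$. In particular they share a value for every $i$, which forces three of the $y_p$ to be equal to one number $y$. If the fourth were different, we would get $u_1=u_2=u_3=y$.
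\end{proof}

\subsection{First integrals}
Given distinct $e_1,e_2,e_3\in\C$, let $E$ be the smooth completion of the curve
\begin{equation}\label{curve}
w_i^2=x-e_i,\qquad i=1,2,3.
\end{equation}
It is an elliptic curve with holomorphic differential $dt=-dx/(2w_1w_2w_3)$, so that $\dot w_i=-w_jw_k$. It has four points at infinity. At these points $w_i$ has a simple pole with residue $\epsilon_i=\pm1$, where $\epsilon_1\epsilon_2\epsilon_3=1$.

Let $M(s)$ be a real-analytic family of skew-Hermitian matrices with constant spectrum, depending on several parameters. Locally $M=q\Lambda q^{-1}$ with $\Lambda$ constant and diagonal. The $2$-form
\[
\omega_M=d\tr(\Lambda q^{-1}dq)
\]
is the pull-back of the Kirillov form, and does not depend on $q$. We have
\begin{equation}\label{tri}
\omega_M=d\tr(M\,dg\,g^{-1})\quad\text{whenever $g^{-1}Mg$ is upper triangular.}
\end{equation}
Indeed, a diagonalizable triangular matrix is conjugate to its diagonal by a unipotent triangular matrix $b$, which locally can be chosen analytic in $s$. Take $q=gb$ and note that $\tr(\Lambda b^{-1}db)=0$.

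The next proof follows a familiar argument for Hitchin systems, compare \cite{Gin}.

\begin{prop}\label{isotropic}
$a)$ Let $a$ be a constant skew-Hermitian matrix, and let $M_j$ be the compressions of $M$ to the eigenspaces of $a$. If the spectrum of $M(s)+za$ is independent of $s$ for all $z$, then each $M_j$ has constant spectrum and $\omega_M=\sum_j\omega_{M_j}$.

$b)$ Let the blocks be labelled by $\Z_2^2$, and let $M=M^{(1)}+M^{(2)}+M^{(3)}$, where $M^{(i)}$ is supported on the blocks $(p,q)$ with $p+q=i$. If the spectrum of $\sum_iw_iM^{(i)}(s)$ is independent of $s$ at every point of \eqref{curve}, then $\omega_M=0$.
\end{prop}

\begin{proof}
In both cases we have a meromorphic matrix function $L$ on a compact curve, which extends holomorphically in $s$ to a polydisc $U$. Let $\Sigma$ be a connected finite branched cover of the curve on which the eigenvalues $\lambda_i$ of $L$ are meromorphic. They do not depend on $s$. Triangularizing $L$ over the field of meromorphic functions on $\Sigma\times U$, we get an $L$-invariant full flag depending meromorphically on the point. Its indeterminacy set has codimension at least two, so it projects to a proper analytic subset of $U$. By continuity it is enough to work near a real point outside this subset.

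Lift the flag locally to a holomorphic matrix $g$, and put $\omega=d\tr(L\,dg\,g^{-1})$, where $d$ acts on $s$ only. Replacing $g$ by $gb$ with $b$ triangular adds the closed form $\sum\lambda_i\,d\log b_{ii}$ to the trace. So $\omega$ is a well-defined meromorphic function on $\Sigma$ with values in $2$-forms. It is holomorphic wherever $L$ is.

$a)$ Over $z=0$ we have $\omega=\omega_M$ by \eqref{tri}. Let $\alpha_j$ be the distinct eigenvalues of $a$. Near $z=\infty$ there is a holomorphic $q=1+q_1/z+\cdots$ with
\[
q^{-1}Lq=\textstyle\bigoplus_j(z\alpha_j+L_j),\qquad L_j=M_j+O(1/z).
\]
The blocks have disjoint spectra. So the spectrum of $L_j$, and hence of $M_j$, is constant, and every invariant subspace splits along the blocks. Up to a constant permutation of columns we may therefore take $g=q\cdot\bigoplus_jg_j$. Since $\tr(dg_j\,g_j^{-1})$ is closed,
\[
\omega=d\tr(L\,dq\,q^{-1})+\textstyle\sum_jd\tr(L_j\,dg_j\,g_j^{-1}).
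\]
The first trace is $d\tr(aq_1)+O(1/z)$. By \eqref{tri}, $\omega$ is holomorphic over $\infty$ with value $\sum_j\omega_{M_j}$. A holomorphic function on $\Sigma$ is constant.

$b)$ Each residue $\sum\epsilon_iM^{(i)}$ of $L\,dt$ is conjugate to $M$ by a constant diagonal matrix of signs. By \eqref{tri}, the residue of $\omega\,dt$ at any point of $\Sigma$ over infinity is a positive multiple of $\omega_M$. These residues add up to zero.
\end{proof}

For a Klein quadruple the Euler equation is a form of the Nahm--Schmid equations, which are known to have a Lax pair \cite{BRR}. We prove integrability for all admissible metrics at once.

\begin{prop}\label{suff}
If $c$ is admissible, the geodesic flow on $\F$ is polynomially integrable.
\end{prop}

\begin{proof}
We construct recursively a Poisson-commutative algebra $\mathcal A$ of $H$-invariant polynomials on $\m$ with two properties. It contains $h$ and the spectral invariants of $M$, and $\omega_M=0$ for every family on which $\mathcal A$ is constant. For one block, $\m=0$.

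\emph{Case 1. $c$ has a realization with admissible clusters.} Let $a$ act as $\sqrt{-1}\,a_i$ on the $i$-th block, so that its eigenspaces correspond to the clusters. Let $\mathcal A$ be generated by the shifts along $a$ and by the algebras of the clusters, evaluated on the compressions $M_j$. The shifts are invariant under the centralizer of $a$, so they commute with all functions of the $M_j$. Thus $\mathcal A$ is commutative, by Proposition \ref{shift}.

The part of $\tr(M+za)^{k+1}$ that is quadratic in $M$ is, modulo the functions $\tr M_j^2\in\mathcal A$, a nonzero multiple of
\[
\sum_{a_i\ne a_j}\frac{a_i^k-a_j^k}{a_i-a_j}\,|M_{ij}|^2 .
\]
As $b_i$ is a polynomial function of $a_i$, we get $h\in\mathcal A$. The second property follows from Proposition \ref{isotropic} $a)$.

\emph{Case 2. The blocks form a Klein quadruple.} Then $\g$ is $\Z_2^2$-graded, $\g^{(0)}=\mathfrak h$, and $C=u_i$ on $\g^{(i)}$. Take $e_i=u_i$ in \eqref{curve}. Let $\mathcal A$ be generated by the functions $F(L)$, where $F$ is a spectral invariant, $L=\sum w_iM^{(i)}$ and $x>\max u_i$. The functions $\tr L^2$ give $h\in\mathcal A$, and the limit $x\to\infty$ gives the spectral invariants of $M$. The second property follows from Proposition \ref{isotropic} $b)$.

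To check commutativity, take $F(L)$ and $F'(L')$ with $x\neq x'$. Put $\xi=\nabla F(L)$, $\eta=\nabla F'(L')$, $w_0=w_0'=0$ and $T_{jk}=(M^{(j+k)},[\xi^{(j)},\eta^{(k)}])$, so that $T_{jj}=0$. From $[L,\xi]=[L',\eta]=0$ we obtain
\[
\textstyle\sum_jw_{j+k}T_{jk}=0,\qquad\sum_kw'_{j+k}T_{jk}=0 .
\]
Let $\rho'_0=w_1w_2w_3$ and $\rho_0=w_1'w_2'w_3'$. For $k\ne0$ let $\rho_k=\rho_0'w_k'/w_k$ and $\rho'_k=\rho_0w_k/w_k'$. Then
\[
(x-x')\,w_jw_k'=\rho_kw_{j+k}-\rho_j'w'_{j+k}\qquad(j\ne k).
\]
Hence the bracket $\pm\sum w_jw_k'T_{jk}$ vanishes.

Finally, add to $\mathcal A$ the shifts of the momentum $\mu$ along a diagonal matrix with simple spectrum. All these functions commute with each other and with $h$. On a generic common level set in $T^*\F$ we have $\omega_M=0$, and $\omega_\mu=0$ by Proposition \ref{isotropic} $a)$. Since $\mu=gMg^{-1}$,
\[
d\tr(Mg^{-1}dg)=\omega_\mu-\omega_M=0 .
\]
So the level set is isotropic, and $N$ of our functions are independent.
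\end{proof}

\section{Obstructions to Integrability}

In this section $G/H$ is arbitrary, and $C$ may be any symmetric $H$-equivariant operator on $\m_\C$.

\subsection{The monodromy group}
Let $\kk\subset\m$ be a semisimple subalgebra such that $C$ preserves $\kk_\C$, and let $K$ be the corresponding connected subgroup. Then \eqref{euler} restricts to $K_\C\times\kk_\C$, which is immersed in $\PP$. Let $\Gamma\subset\kk_\C$ be a non-constant complex trajectory of the Euler equation. Fix $M_0\in\Gamma$ and put $z_0=[e,M_0]\in\PP$.

Continuing the flow along a loop $\gamma$ in $\Gamma$ gives a germ $\phi_\gamma:(\PP,z_0)\to(\PP,s_\gamma^{-1}z_0)$. Here $s_\gamma\in K_\C$, and it fixes $M_0$ because $\mu$ is conserved. The germ $\psi_\gamma=s_\gamma\phi_\gamma$ fixes $z_0$. Since the flow commutes with $G_\C$, the pairs $(s_\gamma,\psi_\gamma)$ form a group. Let $\mathcal M$ be the Zariski closure of the group of differentials $d\psi_\gamma(z_0)$.

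The following is an equivariant form of the theorem of Morales-Ruiz, Ramis and Sim\'o \cite{MR,MRS}. It does not assume that the first integrals are $G$-invariant.

\begin{prop}\label{MRS}
If the flow is rationally integrable, the identity component $\mathcal M^0$ is abelian.
\end{prop}

\begin{proof}
Let $\mathcal G_q$ be the Zariski closure of the group of pairs $(s_\gamma,j^q\psi_\gamma)$, where $j^q$ denotes the $q$-jet at $z_0$. The projections $\mathcal G_{q+1}\to\mathcal G_q$ and $\mathcal G_1\to\mathcal M$ are surjective. So each element of the Lie algebra of $\mathcal M$ lifts to a pair $(\xi,\eta)$ in the inverse limit of the Lie algebras of the $\mathcal G_q$. Here $\xi\in\kk_\C$, and $\eta$ is a formal symplectic vector field vanishing at $z_0$.

Let $f_1/f_2$ be a first integral, with $f_1,f_2$ regular. The relation
\[
(f_1\circ s^{-1}\psi)\,f_2=(f_2\circ s^{-1}\psi)\,f_1
\]
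holds for all $(s_\gamma,\psi_\gamma)$. Up to order $q$ it is an algebraic condition, so it holds on $\mathcal G_q$. Differentiating, we see that $\theta=\eta-\xi_\PP$ annihilates every rational first integral, where $\xi_\PP$ is the vector field generated by $\xi$.

Take a second pair $(\xi',\eta')$ with associated field $\theta'$. Both fields annihilate $N$ independent commuting functions, so $\Omega(\theta,\theta')=0$. Being symplectic, they commute. They also annihilate $\mu$, so they commute with $\xi_\PP$ and $\xi'_\PP$. Thus $[\eta,\eta']=[\xi_\PP,\xi'_\PP]$. The left side vanishes at $z_0$, and $K_\C$ acts locally freely there because $\kk\subset\m$. Therefore $[\xi,\xi']=0$ and $[\eta,\eta']=0$.
\end{proof}

The group $\mathcal M$ preserves the tangent space $\kk_\C\oplus\kk_\C$ of $K_\C\times\kk_\C$, on which
\begin{equation}\label{form}
\Omega\bigl((\xi,Z),(\xi',Z')\bigr)=(Z,\xi')-(Z',\xi)-(M_0,[\xi,\xi']).
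\end{equation}
On the invariant subspace $\kk_\C\oplus0$, the map $d\psi_\gamma$ is $\Ad(s_\gamma)$. On the quotient it is the monodromy of the linearized Euler equation along $\Gamma$.

If $I$ is a nonzero linear form on a vector space, we call the maps $x\mapsto x+I(x)y$, with $y\in\ker I$, the \emph{translations of $I$}.

\begin{lem}\label{heis}
Let an algebraic group act symplectically on a four-dimensional space $W$, fixing a vector $\zeta\ne0$. If its image in $GL(W/\C\zeta)$ contains all translations of $\Omega(\cdot,\zeta)$, then its identity component is not abelian.
\end{lem}

\begin{proof}
The elements of $\mathfrak{sp}(W)$ that kill $\zeta$ and induce infinitesimal translations are the maps $T_y(x)=\Omega(x,\zeta)y+\Omega(x,y)\zeta$ with $y\in\zeta^\Omega$. We have $[T_y,T_{y'}](x)=-2\Omega(y,y')\Omega(x,\zeta)\zeta$. This is nonzero if $y,y'$ span $\zeta^\Omega/\C\zeta$.
\end{proof}

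\subsection{Two linear systems on elliptic curves}

\begin{prop}\label{rank3}
Let $B=(\beta_{ij})$ be a $3\times3$ matrix with zero diagonal and eigenvalues $1,\nu,-1-\nu$, where $\nu\notin\Z$. Let $\lambda\ne0$ satisfy $\lambda B=\lambda$. On the curve \eqref{curve}, the system
\begin{equation}\label{sys}
\dot p_i=\beta_{ij}w_kp_j+\beta_{ik}w_jp_k,\qquad\{i,j,k\}=\{1,2,3\},
\end{equation}
has the first integral $I=\sum\lambda_iw_ip_i$. The Zariski closure of its monodromy group contains all translations of $I$.
\end{prop}

\begin{proof}
The substitution $q_i=w_ip_i$ gives a Fuchsian system on the $x$-sphere,
\[
\frac{dq}{dx}=\frac12(1-B)\,\diag\Bigl(\frac1{x-e_j}\Bigr)\,q ,
\]
for which $I=\sum\lambda_iq_i$ is clearly constant. The monodromy group of \eqref{sys} has finite index in that of the new system, and the translations form a connected group. So it suffices to consider the Zariski closure $\mathcal G$ of the new monodromy group.

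The exponents are $0,0,\frac12$ at each $e_j$, and $0,\frac{\nu-1}2,-\frac{\nu+2}2$ at infinity. The last two belong to the invariant plane $V=\ker I$. On $V$, the local monodromies at the $e_j$ have eigenvalues in $\{1,-1\}$, whereas their product has no such eigenvalue. So $V$ is irreducible.

There is no nonzero invariant vector. Such a vector would be a rational solution, whose order at each singular point is an integral exponent, hence zero. It would therefore be constant. But the columns of $1-B$ are nonzero, so a constant solution vanishes.

The translations in $\mathcal G$ form an invariant subspace of $V$. If it were zero, $\mathcal G$ would act faithfully and irreducibly on $V$, and would be reductive. Then $V$ would have an invariant complement, spanned by an invariant vector. So this subspace is all of $V$.
\end{proof}

\begin{prop}\label{rank2}
Let $R$ be a non-constant $\mathfrak{sl}(2,\C)$-valued elliptic function with simple poles. Suppose that all its residues have eigenvalues $\pm\kappa$, where $\kappa\notin\R$. If the Zariski closure of the monodromy group of $\dot y=Ry$ has abelian identity component, then the values of $R$ have a common eigenvector.
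\end{prop}

\begin{proof}
The local monodromies are semisimple of infinite order. So the identity component is a maximal torus, the group lies in its normalizer, and the local monodromies lie in the torus. After passing to an unramified cover of degree at most two, there is a solution $y$ that is an eigenvector of the whole monodromy group. Near a pole, $y$ is $t^{\pm\kappa}$ times a non-vanishing holomorphic vector. Thus $[y]$ is a holomorphic map from the compact curve to $\mathbb{CP}^1$.

Let $y_1$ be a nonzero component of $y$. The residue theorem for $d\log y_1$ gives $n_1\kappa+n_2=0$, where $n_1\in\Z$ and $n_2$ counts the preimages of the point $\{y_1=0\}$ under $[y]$. As $\kappa\notin\R$, we have $n_2=0$. So $[y]$ is constant.
\end{proof}

\section{Integrable Geodesic Flows}

We say that $\so(r)\subset\m$ is a \emph{diagonal subalgebra} with coefficients $c_{ij}\in\C$ if $(\cdot,\cdot)$ restricts to a multiple of its trace form and $C$ multiplies $E_{ij}-E_{ji}$ by $c_{ij}$.

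\subsection{Flags of $A_3$}

\begin{prop}\label{A3}
If the flow is rationally integrable, the coefficients of any diagonal subalgebra $\so(4)\subset\m$ satisfy $\Psi(u,v)=0$ or $u=v$.
\end{prop}

\begin{proof}
Assume $\Psi=\Psi(u,v)\ne0$. Write $\so(4)=\so(3)\oplus\n$ and $M=(m,p)$ with $m,p\in\C^3$. Viewing $u,v$ as diagonal matrices, the Euler equation is
\begin{equation}\label{mp}
\dot m=m\times um+p\times vp,\qquad \dot p=p\times um+m\times vp .
\end{equation}

\emph{Step 1. If $\Delta(u)\ne0$, then $\Psi/\Delta(u)=\nu(\nu+1)$ for some $\nu\in\Z$.}

Choose numbers $\lambda_i$ with
\begin{equation}\label{lambda}
\lambda_i^2=-\frac1{(u_i-u_j)(u_i-u_k)},\qquad\lambda_1\lambda_2\lambda_3=\frac1{\Delta(u)} .
\end{equation}
Then $m_i=\lambda_iw_i$, $p=0$ is a trajectory $\Gamma$. We choose the $e_i$ so that $m\cdot m=-\sum\lambda_i^2e_i\neq0$. The linearized equation for $p$ is \eqref{sys}, with
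\[
\beta_{ij}=(u_k-v_j)\lambda_k,\qquad\beta_{ji}=(v_i-u_k)\lambda_k\qquad\text{for $(i,j,k)$ cyclic.}
\]
One checks that $\lambda B=\lambda$, so $I=m\cdot p$. As $\tr B=0$, the other eigenvalues of $B$ have the form $\nu,-1-\nu$. By \eqref{id2},
\[
1+\nu(\nu+1)=\tfrac12\tr B^2=\textstyle\sum_{i<j}\beta_{ij}\beta_{ji}=1+\Psi/\Delta(u).
\]

Suppose $\nu\notin\Z$. The space $\n_\C\oplus\n_\C$ is $\mathcal M$-invariant, being the symplectic complement of $\so(3,\C)\oplus\so(3,\C)$. On $\n_\C\oplus0$, the elements $s_\gamma$ act as rotations fixing $m_0$. So $\mathcal M$ fixes $\zeta=(m_0,0)$ and preserves the plane $m_0^\perp\oplus0$, which is symplectic by \eqref{form}. Let $W$ be the symplectic complement of this plane in $\n_\C\oplus\n_\C$. Then $\zeta\in W$, the quotient $W/\C\zeta$ is the space of the variable $p$, and $\Omega(\cdot,\zeta)$ is a nonzero multiple of $I$. By Proposition \ref{rank3} and Lemma \ref{heis}, $\mathcal M^0$ is not abelian. This contradicts Proposition \ref{MRS}.

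\emph{Step 2. A relation among the exponents.}

Put $\sigma=(u+v)/2$, $\delta=(u-v)/2$ and $D=\det(1,\sigma_i,\delta_i^2)$. Then $\Psi=2(\Delta(\sigma)-D)$. Renumbering the four indices by double transpositions preserves $\Psi$, and replaces $u$ by the four vectors $\sigma+\epsilon\delta$ with $\epsilon_i=\pm1$ and $\epsilon_1\epsilon_2\epsilon_3=1$. By Step 1, all four numbers $\Delta(\sigma+\epsilon\delta)/\Psi$ lie in $[0,\frac12]$. Expanding, we find
\begin{equation}\label{expand}
\Delta(\sigma+\epsilon\delta)=\Delta(\sigma)+D+\textstyle\sum_i\epsilon_iD_i,
\end{equation}
where, for $(i,j,k)$ cyclic,
\[
D_i=(\sigma_k-\sigma_j)\bigl(\delta_i(2\sigma_i-\sigma_j-\sigma_k)+2\delta_j\delta_k\bigr)+\delta_i(\delta_j^2-\delta_k^2).
\]
Averaging over $\epsilon$ gives
\[
\frac{\Delta(\sigma)+D}{\Delta(\sigma)-D}\in[0,1].
\]
Hence $\Delta(\sigma)\ne0$, and
\[
\kappa^2:=\frac{D}{\Delta(\sigma)}=\sum_i\frac{\delta_i^2}{(\sigma_i-\sigma_j)(\sigma_i-\sigma_k)}\in[-1,0].
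\]

\emph{Step 3. $\kappa=0$.}

Otherwise $\kappa\notin\R$. In the variables $X=m+p$ and $Y=m-p$, equation \eqref{mp} reads
\[
\dot X=X\times(\sigma X+\delta Y),\qquad\dot Y=Y\times(\sigma Y+\delta X).
\]
Define $\lambda_i$ by \eqref{lambda} with $\sigma$ in place of $u$. Along the trajectory $X_i=\lambda_iw_i$, $Y=0$, the linearized equation for $Y$ is $\dot Y=Y\times\delta X$. Under an isomorphism $(\C^3,\times)\cong\mathfrak{sl}(2,\C)$, this is the system induced by $\dot y=-(\delta X)y$ in the adjoint representation. Since $\sum\delta_i^2\lambda_i^2=-\kappa^2$, the residues of $\delta X$ have eigenvalues $\pm\kappa/2$. By Propositions \ref{MRS} and \ref{rank2}, the values of $\delta X$ have a common eigenvector. The $w_i$ are linearly independent, and any two coordinate vectors generate $\mathfrak{sl}(2,\C)$. So only one $\delta_i$ is nonzero, say $\delta_3$.

Now $Y=(0,0,1)$ is an invariant relation, on which $X$ has the first integrals $X\cdot X$ and $\sigma X\cdot X+2\delta_3X_3$. The closure of a generic level curve is a smooth intersection of two quadrics. It is an elliptic curve with holomorphic differential $dt$, and $X_3$ has simple poles with residues $\pm\lambda_3$ at its four points at infinity. The linearized equation for $(Y_1,Y_2)$ has the matrix
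\[
R=\begin{pmatrix}0&\delta_3X_3+\sigma_3-\sigma_2\\-(\delta_3X_3+\sigma_3-\sigma_1)&0\end{pmatrix},
\]
whose residues have eigenvalues $\pm\kappa$. Since $\sigma_1\ne\sigma_2$, the values of $R$ span all off-diagonal matrices, and have no common eigenvector. This contradicts Propositions \ref{MRS} and \ref{rank2}.

\emph{Step 4. $\delta=0$.}

We now have $D=0$, so $\delta_i^2=\alpha\sigma_i+\beta$ for some $\alpha,\beta$. The four numbers in Step 2 have mean $\frac12$, so they are all equal. By \eqref{expand}, $D_i=0$ for each $i$. With $S=\sigma_1+\sigma_2+\sigma_3$, this says
\[
\delta_i(3\sigma_i-S-\alpha)+2\delta_j\delta_k=0 .
\]
Multiplying by $\delta_i$, we see that the polynomial $(\alpha x+\beta)(3x-S-\alpha)+2\delta_1\delta_2\delta_3$ has the three distinct roots $\sigma_i$. It vanishes identically, so $\alpha=\beta=0$ and $u=v$.
\end{proof}

\begin{cor}
For $u,v\in\C^3$, the Euler equation \eqref{mp} has four independent rational first integrals only in the Manakov case $\Psi(u,v)=0$ and in the product case $u=v$.
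\end{cor}

\begin{proof}
If $\Psi\neq0$, then $h$ is independent of the two Casimir functions. These three functions, a fourth integral, and the two components of $\mu$ in a Cartan subalgebra make the flow on $T^*SO(4)$ rationally integrable.
\end{proof}

\subsection{Flags of $A_4$}
A Klein quadruple remains integrable when its blocks are enlarged, by Proposition \ref{suff}. It does not remain so when one of its indices is doubled.

\begin{prop}\label{twin}
Let $\so(5)\subset\m$ be a diagonal subalgebra in which $\{1,2,3,4\}$ and $\{1,2,3,5\}$ are both Klein. Then the flow is not rationally integrable, whatever the value of $c_{45}$.
\end{prop}

\begin{proof}
Write $\so(5)=\so(4)\oplus\n$. Use the coordinates $(m,p)$ on $\so(4)$, and $(p',M_{45})$ on $\n$, where $p'$ is to the index $5$ as $p$ is to the index $4$. The operator $C$ acts as $u$ on each of $m,p,p'$. With $\lambda_i$ as in \eqref{lambda}, consider the trajectory
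\[
m_i=p_i=\tfrac12\lambda_iw_i,\qquad p'=0,\qquad M_{45}=0,
\]
chosen so that $m\cdot m\ne0$. The linearized equation on $\n_\C$ preserves $M_{45}$. On the hyperplane $M_{45}=0$ it is
\begin{equation}\label{pprime}
\dot p'=p'\times um+m\times up' .
\end{equation}
This is \eqref{sys} with the matrix $\frac12B$, where $B$ is the matrix of Step 1 above for $v=u$. In that case $\Psi/\Delta(u)=2$, so $B$ has eigenvalues $1,1,-2$. Hence the dual system of \eqref{pprime} has the matrix $-\frac12B^T$, with eigenvalues $1,-\frac12,-\frac12$, and Proposition \ref{rank3} applies to it. Its integral $I$ is a multiple of the pairing with the solution $p'=m$ of \eqref{pprime}, because $B\lambda^T=-2\lambda^T$.

The Pfaffian $m\cdot p$ of $M_0$ is nonzero, so $\ad M_0$ is invertible on $\n_\C$. By \eqref{form}, the invariant subspace $\n_\C\oplus0$ is symplectic, and its complement in $\n_\C\oplus\n_\C$ is
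\[
W=\{(\xi,[M_0,\xi]):\xi\in\n_\C\}.
\]
The second projection identifies $W$ with $\n_\C$, on which $\mathcal M$ acts by the monodromy of the linearized equation. The vector $\zeta\in W$ with $\xi=E_{45}-E_{54}$ corresponds to the solution $p'=\pm m$, so it is fixed. By \eqref{form}, $\zeta^\Omega$ is the hyperplane $M_{45}=0$. Thus $W/\C\zeta\cong(\zeta^\Omega)^*$ carries the monodromy of the dual system, and $\Omega(\cdot,\zeta)$ is a multiple of $I$. Lemma \ref{heis} and Proposition \ref{MRS} finish the proof.
\end{proof}

\subsection{Flags of $A_l$, $l\ge1$}
We can now prove the main result. Recall that every invariant metric on $\F$ is diagonal, except possibly for real flags in $\R^4$.

\begin{thm}\label{main}
Let $\F$ be a manifold of real or complex flags with $r$ blocks of arbitrary sizes, equipped with a diagonal metric with coefficients $c=(c_{ij})$. The following are equivalent.

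$a)$ The geodesic flow is polynomially integrable.

$b)$ The geodesic flow is real-analytically integrable.

$c)$ The geodesic flow is rationally integrable.

$d)$ The family $c$ satisfies condition $(*)$ of Corollary \ref{star}.

$e)$ The family $c$ is admissible.
\end{thm}

\begin{proof}
Proposition \ref{classes} gives $a)\Rightarrow b)\Rightarrow c)$. Corollary \ref{star} and Proposition \ref{suff} give $d)\Rightarrow e)\Rightarrow a)$.

Assume $c)$. Choosing one coordinate vector in each block, we obtain a diagonal subalgebra $\so(r)\subset\m$ with coefficients $c$. By Proposition \ref{A3}, every quadruple is Manakov or Klein. Let $Q$ be Klein and $m\notin Q$. By Proposition \ref{twin}, no other quadruple in $Q\cup\{m\}$ is Klein. Proposition \ref{five} now gives $d)$.
\end{proof}

The same proof applies to diagonal left-invariant metrics on $SO(n)$, taking $H$ trivial and all $l_i=1$.

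\begin{cor}
$a)$ A diagonal metric on $\F$ or on $SO(n)$ with pairwise distinct coefficients has integrable geodesic flow if and only if it is a Manakov metric.

$b)$ All diagonal metrics on $\F$ have integrable geodesic flow if and only if $r\le3$.
\end{cor}

\begin{proof}
A Klein quadruple forces two coefficients to be equal, and so does a cluster with more than one index. This proves $a)$. Condition $(*)$ is empty for $r\le3$, and fails for generic $c$ when $r\ge4$.
\end{proof}

\subsection{Flags of $D_l$, $E_6$, $E_7$ and $E_8$}
Let $U$ be a compact simple group of type $A$, $D$ or $E$, with maximal torus $T$. Let $\kk$ be the span of the vectors $X_\alpha-X_{-\alpha}$ of a Chevalley basis, and $K\subset U$ the corresponding connected subgroup. Then $U/T$ is the full complex flag manifold, and $K/(K\cap T)$ is the full real flag manifold of the split form. Call a metric on either of them \emph{diagonal} if $C$ acts by a number $c_\alpha=c_{-\alpha}$ on the summand of each positive root $\alpha$. All invariant metrics on $U/T$ are diagonal. So are those on the real flag manifolds of type $E$, whose summands are inequivalent \cite{PSM}.

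\begin{thm}\label{ADE}
Consider a diagonal metric on $U/T$ or $K/(K\cap T)$ whose coefficients $c_\alpha$, $\alpha>0$, are pairwise distinct. Its geodesic flow is integrable, in any of the three senses, if and only if there are $a,b\in\mathfrak t$ with $a$ regular and
\[
c_\alpha=\alpha(b)/\alpha(a)\qquad\text{for all roots }\alpha .
\]
\end{thm}

\begin{proof}
Suppose the flow is rationally integrable. Every root subsystem of type $A_3$ gives a diagonal subalgebra $\so(4)\subset\kk$. Its coefficients are distinct, so it is Manakov by Proposition \ref{A3}.

We need a linear map $P$ from the root lattice to $\R^2$ such that each $P(\alpha)$ is a nonzero multiple of $(1,c_\alpha)$. The Dynkin diagram is a tree, so we can choose $P$ on the simple roots, one at a time, so that this holds for the roots of height one and two. We continue by induction on the height.

A root $\delta$ of height at least three can be written as $\alpha+\beta+\gamma$, where $\alpha,\beta,\gamma$ and $\beta+\gamma$ are positive roots. Normalize roots to have squared length $2$. Then $(\beta,\gamma)=(\alpha,\beta+\gamma)=-1$, and inner products of positive roots are at least $-1$. Exchanging $\beta$ and $\gamma$ if necessary, we have $(\alpha,\beta)=-1$ and $(\alpha,\gamma)=0$. So $\alpha,\beta,\gamma$ is a basis of a subsystem $A_3$. By induction, five of the six lines joining
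\[
0,\quad P(\alpha),\quad P(\alpha+\beta),\quad P(\delta)
\]
have the required slopes, which are distinct. In particular $P(\delta)\neq0$. Fact (i) in the proof of Proposition \ref{realize} shows that the sixth line has slope $c_\delta$. The two components of $P$ give $a$ and $b$.

The converse goes back to \cite{MF,BJ,MP}, and also follows from Section 3. We have $[a,CM]=[b,M]$, so
\[
\frac d{dt}(M+za)=[M+za,\,CM+zb].
\]
Thus the shifts of $M$ and of $\mu$ along $a$ are first integrals, and they commute by Proposition \ref{shift}. Work in a faithful unitary representation of $U$. Since $a$ is regular, the compressions of an element of $\mathfrak u$ to the eigenspaces of $a$ are those of its $\mathfrak t$-component, which are diagonal matrices in a weight basis. Proposition \ref{isotropic} $a)$ then gives $\omega_M=\omega_\mu=0$ on the common level sets. As in Proposition \ref{suff}, the flow is polynomially integrable.
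\end{proof}

\end{document}
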